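# 3d mirror symmetry for quiver varieties with isolated fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Nakajima quiver variety with finitely many torus fixed points has a 3d mirror in the sense of Aganagic and Okounkov. The quiver is arbitrary. The mirror is the resolved Coulomb branch of a dominant presentation of the variety. We show that it is smooth and match the fixed points. We then prove that the elliptic stable envelopes of the two varieties are restrictions of one elliptic class on their product. The main step is that the $q$-expansion of the off-shell stable envelopes has coefficients in the K-theory of the Coulomb branch.

## Introduction

### 0.1 Introduction

A three-dimensional $N=4$ quiver gauge theory has two branches of vacua. The Higgs branch $X$ is a Nakajima variety. The Coulomb branch $X^!$ was defined by A. Braverman, M. Finkelberg and H. Nakajima [BFN1, BFN3]. The two are expected to exchange equivariant and Kähler parameters.

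M. Aganagic and A. Okounkov made this precise using elliptic stable envelopes [AO1, AO3]: when the fixed points are isolated, the two matrices of stable envelopes should be transposes of each other. Ya. Kononov and A. Smirnov [K, KS] take this as the definition of a dual pair and deduce the wall-crossing of K-theoretic stable envelopes. This leaves open which varieties have a dual.

The duality is known for Grassmannians and full flag varieties [RSVZ, RW], hypertoric varieties [SZ], and bow varieties of finite type $A$ [BR]. In affine type $A$ there are results on quantum K-theory rings [KZ] and on quasiperiods [LR]. For quivers with several loops, even the existence of the expected dual resolution was left open in [FG].

We prove the duality for all quivers by a single argument (Theorems 0.2 and 0.3). In [K] one passes from elliptic cohomology to K-theory, and we go in the opposite direction.

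In chapter 1 we study $X^!$ and restrict certain sheaves of B. Webster to its fixed points. In chapter 2 we show that a theta function satisfying wheel conditions is controlled by a family of constant terms. In chapter 3 we compute these constant terms for zero-dimensional quiver varieties. In chapter 4 we identify the constant terms of stable envelopes with Webster's sheaves and finish by modularity. Chapter 5 contains examples.

### 0.2 Notation on theta functions

Let $E=\mathbb C^\times/q^{\mathbb Z}$ and
$$(y)_\infty=\prod_{k\ge0}(1-q^ky),\qquad \vartheta(y)=(y^{1/2}-y^{-1/2})(qy)_\infty(q/y)_\infty .$$
Both functions are extended multiplicatively to virtual characters. We adjoin square roots of all variables, and write $v=\hbar^{1/2}$, $u=v^{-1}$.

### 0.3 Set-up

Let $\Gamma$ be a finite quiver, with loops and multiple edges allowed. The framing is encoded by a vertex $\infty$, so the dimension vector $d$ has $d_\infty=1$. We use the form
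$$(\beta,\gamma)=2\sum_i\beta_i\gamma_i-\sum_{i\to j}(\beta_i\gamma_j+\beta_j\gamma_i).$$

The group $G=\prod_{i\ne\infty}GL(d_i)$ has rank $n$, maximal torus $T$, cocharacter lattice $\Lambda$, roots $\alpha$ and Weyl group $W$. The coordinates on $T$ are $x_b$, and $x_\infty=1$.

Let $N$ be the space of representations of $\Gamma$, and let $\mathsf A$ be the torus scaling its edges, with coordinates $a$. The letter $w$ runs over the $T\times\mathsf A$-weights of $N$, so the monomial $x^w$ includes $a$. The torus $\mathbb C^\times_v$ scales $T^*N$ with weight $u$.

Let $X=\mu^{-1}(0)/\!/_\theta G$, with $x^\theta$ ample. We take $\theta\cdot\beta\neq0$ whenever $0<\beta\le d$ and $\beta_\infty=0$. **We assume that $X^{\mathsf A}$ is finite and nonempty.**

If $(d,e_i)>0$ for some $i\neq\infty$, a reflection functor [Na] presents the same variety with a smaller $d$. So every $X$ has a *dominant presentation*, which we fix:
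$$d_i>0,\qquad \Gamma\text{ is connected},\qquad (d,e_i)\le0\quad(i\ne\infty).$$
For $0<\beta<d$ put $b_i=\beta_i/d_i$. Since $b_\infty\in\{0,1\}$, we get
$$(\beta,d-\beta)=\sum_id_ib_i(1-b_i)(d,e_i)-\sum_{i\to j}d_id_j(b_i-b_j)^2<0.\tag{0.1}$$

Fix a generic $\sigma\in cochar(\mathsf A)$. The resolved Coulomb branch is
$$X^!=\operatorname{Proj}\bigoplus_{k\ge0}\mathcal A_{k\sigma},$$
where $\mathcal A_m$ is the homology of the space of triples with flavor coweight $m$ [BFN3]. The Kähler torus $\mathsf K$ of $X$, with coordinates $z_i$ for $i\neq\infty$, acts on it. A monopole operator of charge $\lambda$ has degree
$$\Delta(\lambda)=\sum_w|w(\lambda)|-2\sum_{\alpha>0}|\alpha(\lambda)|$$
and weight $z^\lambda u^{\Delta(\lambda)}$ under $\mathsf T^!=\mathsf K\times\mathbb C^\times_v$.

Let $1_\beta\in\Lambda$ have $\beta_i$ coordinates equal to $1$ at the vertex $i$, and the others zero. Every $\lambda\in\Lambda$ is a sum of layers $\pm1_\beta$ on which $\Delta$ is additive, and $\Delta(\pm1_\beta)=-(\beta,d-\beta)$. So $\operatorname{Spec}\mathcal A_0$ is a cone by (0.1).

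The covering quiver has vertices $(i,l)$ with $l\in\mathbb Z$, and edges $(i,l)\to(j,l-\sigma_e)$ for each $e\colon i\to j$. A nonzero dimension vector on it is *admissible* if its image is at most $d$. Lifts of $\infty$ are again called $\infty$.

**Lemma 0.1.** *An admissible $\gamma$ has $(\gamma,\gamma)\ge2$. In particular its support is a forest. If $\gamma\neq e_\infty$ is connected, then $(\gamma,e_i)>0$ for some $i\ne\infty$.*

**Proof.** A minimal $\gamma$ with $(\gamma,\gamma)\le0$ is connected and has all $(\gamma,e_i)\le0$, so it is an imaginary root. If its image is smaller than $d$, then (0.1) gives a vertex $i$ such that $(\gamma,e_i)<0$ and $\gamma+e_i$ is admissible. Then $\gamma+e_i$ is again an imaginary root. We end with an imaginary root over $d$. By [CB] its quiver variety is a component of $X^\sigma$ of positive dimension, a contradiction. If the last claim failed, we would have $(\gamma,\gamma)\le\gamma_\infty(\gamma,e_\infty)\le1$. ∎

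If $\gamma_\infty=1$ and $(\gamma,\gamma)=2$, the lemma gives a chain of real roots
$$e_\infty=\gamma^0<\gamma^1<\dots<\gamma,\qquad \gamma^k=\gamma^{k-1}+e_{i_k},\quad(\gamma^k,e_{i_k})=1.\tag{0.2}$$

A *type* is a connected $\gamma$ over $d$ with $\infty$ at level $0$. Its levels define a dominant lift $\xi=\xi_\gamma$ of $\sigma$ to $T\times\mathsf A$. The centralizer $G_\gamma$ and the fixed subspace $N_\gamma$ of $\xi$ are the quiver data of $\gamma$. Since the support is a tree, $\xi$ extends to a lift $a\mapsto\xi_\gamma(a)$ of $\mathsf A$ which centralizes $G_\gamma$ and fixes $N_\gamma$.

The points of $X^{\mathsf A}$ are the types with $(\gamma,\gamma)=2$. Put
$$\rho_\gamma=\sum_w\operatorname{sgn}w(\xi)\,w-2\sum_{\alpha(\xi)>0}\alpha,\qquad z_\gamma^\lambda=z^\lambda v^{-\rho_\gamma(\lambda)},\qquad \ell(\gamma)=\theta\cdot\xi_\gamma ,$$
and write $z_\gamma^\beta$ for $z_\gamma^{1_\beta}$. For $\gamma\in X^{\mathsf A}$ put
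$$B(\gamma)=\{0<\beta<\gamma:\ \beta_\infty=0,\ (\beta,\gamma-\beta)=-1\}.$$
By Lemma 0.1, $(\gamma,\beta)=1$ for $\beta\in B(\gamma)$.

**Theorem 0.2.** *The variety $X^!$ is smooth and symplectic. Its $\mathsf K$-fixed points $p^!$ are indexed by $p\in X^{\mathsf A}$, and*
$$T_{p^!}X^!=v\sum_{\beta\in B(p)}(z_p^\beta+z_p^{-\beta}).$$
*For each $m\in cochar(\mathsf A)$ there is a line bundle $L_m$ with weights $z_p^{\xi_p(m)}$. The weights of $L_\sigma$ are those of the ample bundle.*

Tangent characters of this kind are conjectured in [DKL] and proved there for Dynkin quivers.

### 0.4 Elliptic stable envelopes

On $X$ we use the stable envelopes of [AO1] for the chamber $-\sigma$, the polarization $uN-\mathfrak g$ and the Kähler parameter $z^{-1}v^{\det N}$. They are normalized by $\operatorname{Stab}^X(p)|_p=\vartheta(N_p^-)$, where $N_p^-$ is the $\sigma$-positive part of $T_pX$.

A Coulomb branch does not come with a polarization, so we recall the definitions in a form that does not need one. Let $Y$ be $X$, $X^!$ or $X\times X^!$, with its torus $\mathsf T$. The scheme $\operatorname{Ell}_{\mathsf T}(Y)$ is finite and flat over $\operatorname{Ell}_{\mathsf T}(pt)$. Its components meet over *torsion divisors*, on which a primitive character takes a torsion value $\zeta\in E$.

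Since $SL_2(\mathbb Z)$ is transitive on points of a given order, we can choose the presentation $E=\mathbb C^\times/q^{\mathbb Z}$ so that $\zeta$ is a root of unity. Near a general point of the divisor, $\operatorname{Ell}_{\mathsf T}(Y)$ then becomes $\operatorname{Spec}K_{\mathsf T}(Y)$. We call this a *K-theoretic chart*.

An *elliptic class of parity* $L\in\operatorname{Pic}Y$ is a collection of holomorphic theta functions, one for each fixed point, which lies in $L^{1/2}K_{\mathsf T}(Y)^{an}$ in every chart. Supports are also read in the charts. Suppose the functions have the quasiperiods of $\Theta(V)\otimes\mathcal U$, where $\mathcal U$ is the Poincaré bundle, and $L=\det V$. By Hartogs' theorem, such a class is then the same as a section of that bundle.

Let $\delta\in cochar(\mathsf A)$ scale all edges with weight one, and let $N^-_{p^!}$ be the $\theta$-negative part of the tangent space. The *stable envelope* of $r^!$ is an elliptic class $s$ of parity $L_\delta$, depending on a Kähler parameter $a\in\mathsf A$, such that:

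1. $s$ is supported on the $\theta$-attracting locus, $s|_{r^!}=\vartheta(N^-_{r^!})$, and $s|_{p^!}=0$ if $p\ne r$ and $\ell(p)\ge\ell(r)$;
2. the shift $z\to q^tz$ multiplies $s|_{p^!}/\prod_{\beta\in B(p)}\vartheta(z_p^\beta)$ by $\xi_p(a)^{-t}$ times a factor independent of $p$.

It is unique by the usual argument. Take a point $p^!$ with maximal $\ell$ where the difference of two such classes is nonzero. There the difference divided by $\vartheta(N^-_{p^!})$ is a holomorphic section of a nontrivial bundle of degree zero, which is impossible.

If $X^!$ has a polarization with determinant $L_\delta$ modulo squares, these are the stable envelopes of [AO1], with $a$ shifted by a power of $v$.

**Theorem 0.3 (3d mirror symmetry).** *The stable envelopes of $X^!$ exist. There are signs $\varsigma_p$ and an elliptic class $\mathfrak m$ on $X\times X^!$ such that*
$$\mathfrak m|_{(r,p^!)}=\varsigma_p\,\vartheta(N^-_{p^!})\operatorname{Stab}^X(p)|_r=\varsigma_r\,\vartheta(N_r^-)\operatorname{Stab}^{X^!}(r^!)|_{p^!}.$$

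Thus $a$ and $z$ are exchanged, $\hbar^!=\hbar^{-1}$, and the orders defined by the ample bundles are reversed. On both sides the Kähler variables are those of the tautological line bundles.

## Chapter 1: Coulomb branches

### 1.1 Smoothness

We use the following facts from [BFN1, §§3, 5, 6].

- The Coulomb branch $\mathcal M(G,N)$ is a Poisson variety over $\mathfrak t/W$. It is symplectic on its smooth locus, and the bracket has degree $-2$. It has birational coordinates with $\{\varphi_b,\mathsf y_c\}=\delta_{bc}\mathsf y_c$.
- Over the formal neighborhood of $\varphi\in\mathfrak t$, it is isomorphic to the Coulomb branch of the centralizer of $\varphi$ acting on $N^\varphi$.
- Its coordinate ring is filtered by $\sum_{\alpha>0}|\alpha(\lambda)|$. The graded ring is finitely generated and equals $\bigoplus_{\lambda\text{ dominant}}\mathbb C[\mathfrak t]^{W_\lambda}\mathsf r^\lambda$. Here $\mathsf r^\lambda\mathsf r^\mu=\mathsf r^{\lambda+\mu}$ unless some $w$ has opposite signs on $\lambda$ and $\mu$. Each such $w$ contributes a positive power of itself.

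**Proposition 1.1.** *For connected admissible $\gamma$, the Coulomb branch $\mathcal M(\gamma)$ is smooth. The variety $X^!$ is smooth and symplectic.*

**Proof.** For one vertex, $\mathcal M(\gamma)$ is a point or the universal centralizer of $GL(k)$, which is smooth. In general, induction and the local description show that the singular locus lies over the set where all $\varphi_b$ are equal, with $\varphi_\infty=0$.

Choose $i\neq\infty$ with $m=(\gamma,e_i)>0$. Consider the monopole operators at $i$ [BFN2, Appendix A]:
$$\mathsf r_+=\sum_b\frac{\varphi_b^{m-1}P_+(\varphi_b)\,\mathsf y_b}{\prod_{c\ne b}(\varphi_b-\varphi_c)},\qquad \mathsf r_-=\sum_b\frac{P_-(\varphi_b)\,\mathsf y_b^{-1}}{\prod_{c\ne b}(\varphi_b-\varphi_c)}.$$
Here $\pm P_+P_-$ is the monic polynomial of degree $2\gamma_i-m$ whose roots are the adjacent variables. The cross terms in $\{\mathsf r_+,\mathsf r_-\}$ cancel. Up to a common sign, the diagonal terms are the residues of
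$$\zeta^{m-1}P_+(\zeta)P_-(\zeta)\,d\zeta\Big/\prod_b(\zeta-\varphi_b)^2 .$$
So $\{\mathsf r_+,\mathsf r_-\}=\pm1$.

The ideal of the singular locus is Poisson. It contains the difference of the averages of $\varphi$ at $i$ and at another vertex. Hence it contains $\mathsf r_+$, and then $1$.

Now choose $k$ so that $\bigoplus_j\mathcal A_{jk\sigma}$ is generated by $j\le1$. Let $\widetilde{\mathcal M}=\mathcal M(G\times\mathbb C^\times,N)$, where $\mathbb C^\times$ acts by $k\sigma$, and let $\varphi_0$ be the new coordinate. Over $\varphi_0\ne0$ the local models are products of $T^*\mathbb C^\times$ and varieties $\mathcal M(\gamma)$. So $\varphi_0$ vanishes on the singular locus.

A function $f$ of flavor charge one satisfies $\{\varphi_0,f\}=f$, so it vanishes there too. Thus $\{f\neq0\}$ is smooth, and $d\varphi_0\ne0$ on it. The symplectic reductions $\{\varphi_0=0,\ f=1\}$ cover $X^!$. ∎

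### 1.2 Webster's modules

Call $\eta\in(\Lambda\oplus\mathbb Z\sigma)_{\mathbb R}$ *generic* if no $w(\eta)$ or $\alpha(\eta)$ is an integer. The lattice $\bigoplus_w\mathsf t^{\lfloor w(\eta)\rfloor}N_w[[\mathsf t]]$ is stable under the Iwahori subgroup of $\eta$. Substituting it for one copy of $N[[\mathsf t]]$ in the space of triples gives a graded module $\mathcal A^\eta$ over $\bigoplus\mathcal A_{k\sigma}$ [W, §2.2]. Let $\mathcal T^\eta$ be the associated sheaf.

The Iwahori cells give a $\mathbb C[\mathfrak t]$-basis of $\mathcal A^\eta$ indexed by $\lambda\in\Lambda+\mathbb Z_{\ge0}\sigma$. After an overall shift, its weights are $z^\lambda u^{\Delta(\eta,\lambda)}$, where
$$\Delta(\eta,\lambda)=\sum_w\big|\lfloor w(\eta)\rfloor-w(\lambda)\big|-2\sum_{\alpha>0}\big|\lfloor\alpha(\eta)\rfloor+\tfrac12-\alpha(\lambda)\big|.\tag{1.1}$$

The module $\operatorname{gr}\mathcal A^\eta$ has one component for each dominant $\lambda$, and it is finitely generated. Indeed, consider the fan cut out by all $w$ and $\alpha$. Suppose $\mu$ lies in the closure of the cone of $\lambda$, and every $w$ or $\alpha$ that is nonzero on $\mu$ is large on $\lambda$. Multiplication by $\mathsf r^\mu$ from component $\lambda$ to component $\lambda+\mu$ is injective by localization. By (1.1) the Hilbert series agree, so it is bijective.

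The same construction applies to $(G_\gamma,N_\gamma)$, without $\sigma$.

### 1.3 Traces

In this section $G,N,W$ refer to a type $\gamma$, with an independent $z_i$ at each vertex $i\ne\infty$ of its support.

A small $\eta\in\Lambda_{\mathbb R}$ defines a word in letters $e_i$: list the vertices of its coordinates, including $\eta_\infty=0$, in decreasing order of the coordinates. Let $\mathbf U$ be the positive half of the quantum group of the support, with parameter $v$.

A *$z$-trace* is a locally constant $W$-invariant function $f$ of generic $\eta$ such that $f(\eta+\lambda)=z^\lambda f(\eta)$ and the values of $f$ on words satisfy the quantum Serre relations. It is determined by a functional on $\mathbf U_\gamma$ with $f(e_iV)=z_if(Ve_i)$ for $i\neq\infty$.

**Lemma 1.2.** *Let $\gamma$ be admissible with $\gamma_\infty=1$. Then $(\mathbf U/\sum_{i\ne\infty}e_i\mathbf U)_\gamma$ has dimension at most $1$, and it is zero unless $(\gamma,\gamma)=2$. The same holds for the space of $z$-traces, if the $z_i$ are algebraically independent over $\mathbb C(v)$.*

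**Proof.** Dimensions can only grow when we specialize first to $z=0$ and then to $v=1$. At $v=1$, the Gabber–Kac and PBW theorems identify the quotient with the root space of $\gamma$. ∎

The Hilbert series of $\mathcal A^\eta$ is
$$M(\eta)=(1-u^2)^{-n}\sum_{\lambda\in\Lambda}z^\lambda u^{\Delta(\eta,\lambda)}.$$
On each face of each Weyl chamber it is a finite sum of multiple geometric series with ratios $z^{\pm\beta}u^k$. We regard it as a rational function.

Let $\operatorname{dist}(\eta,\eta')$ be the number of hyperplanes $w\in\mathbb Z$ between the two points, minus twice the number of hyperplanes $\alpha\in\mathbb Z$. Put
$$M(\eta,\eta')=(1-u^2)^{-n}\sum_{\lambda\in\Lambda,\ \pi\in W}z^\lambda u^{\operatorname{dist}(\eta,\pi\eta'+\lambda)}.$$
Exchanging $\eta$ and $\eta'$ inverts $z$.

Let $\varepsilon\in\Lambda$ be the central cocharacter with all $w(\varepsilon)=1$. Let $\eta_0$ be a generic point near a small positive multiple of $\varepsilon$. Write $[W]=\prod_i[\gamma_i]!$ for the product of symmetric quantum factorials, and $H_\gamma$ for the Hilbert series of $\mathcal M(\gamma)$. Summing over $W$ gives
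$$M(\eta,\eta_0)=[W]\,M(\eta),\qquad M(\eta_0)=[W]\,H_\gamma .$$

**Proposition 1.3.** *If $(\gamma,\gamma)>2$, then $H_\gamma=0$. If $(\gamma,\gamma)=2$, then $|B(\gamma)|=n$ and*
$$H_\gamma^{-1}=\prod_{\beta\in B(\gamma)}(1-uz^\beta)(1-uz^{-\beta}).$$
*In this case $\tau(\eta;z)=M(\eta)/H_\gamma$ is a $z$-trace with values in Laurent polynomials, and*
$$M(\eta,\eta')=\tau(\eta;z)\,\tau(\eta';z^{-1})\,H_\gamma.\tag{1.2}$$

**Proof.** On words, $(\eta\,|\,\eta')=\sum_\pi u^{\operatorname{dist}(\eta,\pi\eta')}$ is Lusztig's form. Its radical is an ideal containing the Serre relations [L, Chapter 1].

For small $\eta$ and any $\eta'$, the sum over the $W$-orbit of $\eta'$ is a fixed power of $u$ times $(\eta\,|\,\bar\eta')$. Here $\bar\eta'$ is a small positive multiple of $\eta'$. So $M(\cdot,\eta')$ is a $z$-trace. Lemma 1.2 now gives the vanishing and (1.2).

If $(\gamma,\gamma)=2$, then $-(\beta,\gamma-\beta)\ge1$ for $0<\beta<\gamma$ by Lemma 0.1. So $\mathcal M(\gamma)$ is a smooth cone, that is, a vector space. Its symplectic form has degree $2$, so its $2n$ coordinates have degree $1$. These are the $\mathsf r^{\pm1_\beta}$ with $\beta\in B(\gamma)$. Finally, $\mathcal A^\eta$ is finitely generated over this polynomial ring. ∎

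### 1.4 Fixed points

We return to $d$. For a type $\gamma$ put
$$\kappa_\gamma(\eta)=\sum_w\operatorname{sgn}w(\xi)\lfloor w(\eta)\rfloor-2\sum_{\alpha(\xi)>0}\big(\lfloor\alpha(\eta)\rfloor+\tfrac12\big).$$
Functions attached to $(G_\gamma,N_\gamma)$ are evaluated on $\eta$ modulo $\mathbb R\xi$.

**Proposition 1.4.** *Theorem 0.2 holds, and*
$$[\mathcal T^\eta]\big|_{p^!}=\sum_{\pi\in W_p\backslash W}v^{\kappa_p(\pi\eta)}\,\tau_p(\pi\eta;z_p).\tag{1.3}$$

**Proof.** The Rees construction degenerates $X^!$ to $\operatorname{Proj}\operatorname{gr}\bigoplus\mathcal A_{k\sigma}$.

The dominant vertices of the arrangement $\{w=0\},\{\alpha=0\}$ in $\Lambda_{\mathbb R}+\sigma$ are exactly the $\xi_\gamma$. If $\xi$ is a vertex in the closure of the cone of $\lambda$, then a high power of $f\mathsf r^\lambda$ is divisible by $\mathsf r^\xi$. So the special fiber is covered by the charts $\mathsf r^\xi\ne0$.

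The ring of such a chart is $\operatorname{gr}\mathbb C[\mathcal M(\gamma)]$, with $z$ replaced by $z_\gamma$. It is generated by symmetric polynomials of positive degree and the elements $f\mathsf r^{\pm1_\beta}$, as in [We]. All these have nontrivial $\mathsf T^!$-weight. So the fixed scheme of the special fiber consists of one reduced point for each type.

The fixed scheme of the family is proper over $\mathbb A^1$ and is preserved by dilations of $\mathbb A^1$. So each of its components is a section or lies over $0$.

The *local character* of a sheaf is the coefficient of a fixed point in its localized class. It is constant along the sections and vanishes at the other components, because specialization commutes with pushforward. In a chart it is the sum of the Hilbert series, by the Koszul complex.

For the structure sheaf the local character is $H_\gamma(z_\gamma)$. At a smooth point it equals $1/\bigwedge^\bullet T^\vee$, which is nonzero. Propositions 1.1 and 1.3 now give the bijection of $\mathsf T^!$-fixed points, and the tangent weights up to inversion.

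By the symplectic form, $T_{p^!}=v\sum(y+y^{-1})$ with every $y$ positive for $\theta$. Inverting the negative weights gives $(v+u)\sum y$, and this determines $\sum y$. No tangent weight is trivial on $\mathsf K$. Every $\mathsf K$-fixed component contains a $\mathsf T^!$-fixed point, so the two fixed sets agree.

For $k\gg0$ we have
$$\Delta(\eta,k\xi+\mu)=\rho_\gamma(k\xi+\mu)-\kappa_\gamma(\eta)+\Delta_\gamma(\eta,\mu).$$
So $\mathcal T^\eta$ has local character $\sum_\pi v^{\kappa_\gamma(\pi\eta)}M_\gamma(\pi\eta)$ at $z_\gamma$. This gives (1.3).

In the same way, the sheaf of $\bigoplus_k\mathcal A_{m+k\sigma}$ has local character $z_p^{\xi_p(m)}H_p$. Its determinant is $L_m$. ∎

### 1.5 A hook formula

Let $\gamma\in X^{\mathsf A}$, in the notation of section 1.3. Along the chain (0.2) define
$$Q_0=e_\infty,\qquad Q_k=e_{i_k}Q_{k-1}-vQ_{k-1}e_{i_k}.$$
Let $Q^+=Q_n$, and let $Q^-$ be obtained from it by reversing the words. Put $\hat\tau=z^{\varepsilon/2}\tau$.

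**Proposition 1.5.** *For some $\nu$, up to a sign,*
$$\hat\tau(Q^\pm;z)=z^{\pm\nu}\prod_{\beta\in B(\gamma)}\big(z^{\pm\beta/2}-vz^{\mp\beta/2}\big).$$

**Proof.** Let $\partial_j$ and $\partial_j'$ be the adjoints of left and right multiplication by $e_j$. They delete a letter $e_j$ with the factor $u^{-(e_j,\beta)}$, where $\beta$ is the degree of the letters to its left, respectively right.

Since $(\gamma^{k-1},e_{i_k})=-1$, induction gives $\partial_jQ_k=0$ for $j\ne\infty$. So $Q^+$ pairs only with words that begin with $e_\infty$. Therefore, for small $\eta'$, the $u$-adic expansion of $M(Q^+,\eta')$ involves only $\lambda\le0$. By symmetry, $M(Q^+,Q^+)$ involves only $\lambda=0$.

Let $i=i_k$. The element $\partial'_iQ_{k-1}$ is killed by all $\partial_j$ with $j\neq\infty$, and its degree has norm $6$. By Lemma 1.2 it lies in the radical. Hence
$$\partial_i'Q_k\equiv(u-v)Q_{k-1},\qquad (Q_k|Q_k)=v^2(1-u^2)(Q_{k-1}|Q_{k-1}).$$
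So $M(Q^+,Q^+)=v^{2n}$.

Consider
$$g(z)=\frac{\tau(Q^+;z)}{\prod_\beta(1-uz^\beta)}=M(Q^+)\prod_\beta(1-uz^{-\beta}).$$
The first expression bounds the $z$-exponents of its expansion from below, and the second from above. So $g$ is a Laurent polynomial. By (1.2), $g(z)g(z^{-1})=v^{2n}$, so $g$ is $\pm v^n$ times a monomial in $z$.

This proves the formula for $Q^+$. The substitution $\lambda\to-\lambda-\varepsilon$ in (1.1) gives $\hat\tau(-\eta;z)=\hat\tau(\eta;z^{-1})$, which proves it for $Q^-$. ∎

## Chapter 2: Theta functions with wheel conditions

### 2.1 Constant terms

Let $\mathcal V$ be a vector space over $\mathbb C(v^{1/2})$. We consider $W$-symmetric Laurent series $\Psi$ in $q$ with coefficients in $\prod_wx^{w/2}\cdot\mathcal V[x^{\pm1},a^{\pm1}]$.

We call $\Psi$ *quasiperiodic* if each shift by $q^\lambda$, $\lambda\in\Lambda\oplus\mathbb Z\sigma$, multiplies $\Psi/\vartheta(N)$ by an invertible operator on $\mathcal V$.

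It satisfies the *wheel conditions* of Feigin and Odesskii if it vanishes at
$$x_b=vy,\qquad x_c=uy.$$
Here $x_b,x_c$ are distinct variables at one vertex, $x_b/y$ is a $T\times\mathsf A$-weight of $T^*N$, and $y$ involves neither $x_b$ nor $x_c$. Classes supported on $\mu^{-1}(0)$ satisfy these conditions, because this subtorus fixes a vector with two nonzero entries and $\mu\neq0$ [Z].

A point $\eta$ gives every monomial an *order*: $q$ has order $1$, and a character has order equal to its value on $\eta$. A quasiperiodic series has finitely many terms below any given order. This is clear at lattice points, and follows elsewhere by convexity.

For a monomial $y$ of order $\nu\notin\mathbb Z$ put
$$y_+=q^{-\lfloor\nu\rfloor}y,\qquad y_-=q/y_+,\qquad\langle y\rangle_c=(cy_+)_\infty(cy_-)_\infty.$$
Then $\vartheta(y)/\langle y\rangle_1$ is a monomial up to sign, and
$$\frac{\vartheta(cy)}{\vartheta(y)}=c^{-\lfloor\nu\rfloor-1/2}\,\frac{(cy_+)_\infty(c^{-1}y_-)_\infty}{\langle y\rangle_1}.\tag{2.1}$$

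For generic $\eta$, expand by order and take the constant term in $x$:
$$I^\eta(\Psi)=\operatorname{CT}_x\left[\frac{\Psi}{\vartheta(N)}\prod_w\frac{\langle x^w\rangle_1}{\langle x^w\rangle_v}\prod_{\alpha>0}\frac{\langle x^\alpha\rangle_1}{\langle x^\alpha\rangle_{u^2}}\right].$$
These are versions of the Mellin–Barnes integrals of [AO2, O], with the ordered contours used for shuffle algebras [Ne].

### 2.2 A vanishing theorem

**Lemma 2.1.** *Let $y_1,\dots,y_l$ be independent variables, with $l<2k$. Let $P(x_1,\dots,x_k)$ be symmetric of degree at most $l-2$ in each variable, with $P(vy_j,uy_j,x_3,\dots)=0$ for all $j$. Then $P=0$.*

**Proof.** By semicontinuity we may take $v=1$. Write
$$\frac{P}{\prod_{b,j}(x_b-y_j)}=\sum_{j_1,\dots,j_k}\frac{c_{j_1\dots j_k}}{\prod_b(x_b-y_{j_b})}.$$
The coefficients are symmetric and vanish when two indices agree. So $c$ is a function on $k$-subsets. The degree bound gives $\sum_{j\notin J}c_{J\cup j}=0$ for each $(k-1)$-subset $J$. This lowering operator of $\mathfrak{sl}_2$ on $(\mathbb C^2)^{\otimes l}$ is injective for $2k>l$. ∎

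**Theorem 2.2.** *Let $\Psi$ be quasiperiodic and satisfy the wheel conditions. Suppose that for every generic $\eta$, the series $I^\eta(\Psi)$ contains only monomials $a^\nu$ with $\nu(\sigma)>0$. Then $\Psi=0$.*

**Proof.** Suppose $\Psi\neq0$. The function
$$f(\eta)=\operatorname{ord}_\eta\Psi-\operatorname{ord}_\eta\vartheta(N)$$
is periodic and piecewise linear. So its minimum $f_0(s)$ on $\Lambda_{\mathbb R}+s\sigma$ is periodic and Lipschitz.

Fix an irrational $s$. Call $w$ *tight* at $\eta$ if $w(\eta)\in\mathbb Z$. Choose a minimizer $\eta$ with the fewest tight weights, and let $P$ be the leading part of $\Psi$ at $\eta$. We claim that no weight is tight.

Otherwise, consider a connected group of variables joined by tight weights and integral roots, containing a tight weight. After a translation by $\Lambda$, their coordinates have the form $c+js$ with $j\in\mathbb Z$. The levels $j$ define a connected admissible $\gamma$ whose edges are exactly the tight weights of the group.

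By Lemma 0.1, some vertex $i\ne\infty$ has $k$ variables and $l$ adjacent variables, with $1\le l<2k$. In each of these $k$ variables, the exponents of the leading part of $\vartheta(N)$ span an interval of length $l$. The exponents of $P$ lie in this interval, since $\eta$ is a minimizer. They avoid its endpoints, since otherwise moving that coordinate would give a minimizer with fewer tight weights.

The polynomial $P$ inherits the wheel conditions. So $P=0$ by Lemma 2.1, which proves the claim.

The leading part of $\vartheta(N)$ is therefore a monomial. By minimality, all terms of $P$ have the same $x$-exponent as this monomial, and we may move $\eta$ to a generic point. The ratio of the two leading parts is then the leading part of $I^\eta(\Psi)$. So it contains a term $q^ja^\nu$ with $\nu(\sigma)\ge1$.

Hence $f_0(s')\le f_0(s)-(s-s')$ for $s'$ slightly smaller than $s$. So $f_0'\ge1$ almost everywhere, which contradicts periodicity. ∎

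## Chapter 3: Zero-dimensional quiver varieties

In this chapter $G,N,W,z$ refer to $\gamma\in X^{\mathsf A}$, as in section 1.3, and $\beta$ runs over $B(\gamma)$. Let $t_0$ be the character of $G$ with components $(\gamma,e_i)$, so that $t_0\cdot\beta=1$.

### 3.1 Two residue computations

For small $\eta$ we have $I^\eta(\Psi)=\langle\Psi\Phi\rangle(\eta)$, where
$$\Phi=\prod_\alpha\frac{(qx^\alpha)_\infty}{(qu^2x^\alpha)_\infty}\prod_w\frac1{(qvx^w)_\infty(qvx^{-w})_\infty},$$
$$\langle P\rangle(\eta)=(-1)^{\#\{w(\eta)>0\}}\operatorname{CT}\ P\prod_wg(y_w)\prod_{\alpha>0}R(y_\alpha).\tag{3.1}$$
Here $g(y)=y^{1/2}/(1-vy)$ and $R(y)=(1-y)/(1-u^2y)$. The monomial $y_w$ is whichever of $x^{\pm w}$ has positive order, and likewise for $y_\alpha$.

Take $|v|<1$. The constant term is an integral over a torus on which earlier letters have much smaller variables. We also need
$$\chi(P)=\frac1{|W|}\oint_{|x|=1}P\,\frac{\prod_\alpha(1-x^\alpha)}{\prod_w(1-vx^w)(1-vx^{-w})}\prod_b\frac{dx_b}{2\pi ix_b},$$
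which is the Euler characteristic on the stack $T^*N/G$.

**Proposition 3.1.** *Let $P$ be a symmetric Laurent polynomial times $\prod x^{w/2}$, satisfying the wheel conditions. Then $\langle P\rangle$ satisfies the Serre relations. Up to signs independent of $P$,*
$$\langle P\rangle(Q^\pm)=v^{\dim G}(u-v)^n\,\chi(x^{\pm t_0/2}P).$$

**Proof.** Consider three consecutive letters $e_i,e_i,e_j$ with $i,j$ adjacent, and variables $x_1,x_2,y$. The Serre combination of the integrands is a function symmetric in $x_1,x_2$ times
$$R(\tfrac{x_1}{x_2})\Big[g(\tfrac{x_1}y)g(\tfrac{x_2}y)+(v+u)g(\tfrac{x_1}y)g(\tfrac y{x_2})+g(\tfrac y{x_1})g(\tfrac y{x_2})\Big].$$
Over the symmetric denominator $\prod_b(y-vx_b)(x_b-vy)$, the bracket has numerator $(u-v)y^2(x_1x_2)^{1/2}(x_1-v^2x_2)$. So the combination is antisymmetric and has no pole at $x_1=v^2x_2$.

Move the three contours to $|x_1|=|x_2|=|y|$, where the total integral is zero. Only the pole $x_1=v^2x_2$ is crossed, and the three residues add up to zero as functions. Their contours lie in the annulus $|y|\le|x_2|\le|u^2y|$. The only possible pole there is a simple one at $x_2=uy$, and the wheel condition cancels it. This proves the Serre relations.

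For the second claim we use induction along (0.2). Let $\gamma=\gamma'+e_i$ be the last step. Let $x_1,\dots,x_k$ be the variables at $i$, and $y_1,\dots,y_{2k-1}$ the adjacent ones.

Let $D_-P$ and $D_+P$ be the results of integrating out $x_k$, together with its factors in (3.1), over a very small and a very large circle. They satisfy the wheel conditions for $\gamma'$. Since $2k-1$ is odd,
$$\langle P\rangle(Q_n)=\pm\langle D_-P+vD_+P\rangle(Q_{n-1}).$$
So it suffices to prove
$$\chi'\big(x^{t_0'/2}(D_-P+vD_+P)\big)=(-v^2)^{k-1}(1-v^2)\,\chi(x^{t_0/2}P),\tag{3.2}$$
where primes refer to $\gamma'$.

The two integrands on the left are the integrand of $\chi(P)$ times $x^{t'_0/2}h_-(x_k)$ and $vx^{t'_0/2}h_+(x_k)$. Here
$$h_-(x_b)=\frac{\prod_j(x_b/y_j)^{1/2}(1-vy_j/x_b)}{\prod_{c\ne b}(1-x_c/x_b)(1-u^2x_b/x_c)},$$
and $h_+$ is obtained by inverting all $x$ and $y$. The residue theorem for $\prod_j(\zeta-vy_j)\,d\zeta/\prod_b(\zeta-x_b)(\zeta-v^2x_b)$ gives
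$$\sum_b\big(h_-(x_b)+vh_+(x_b)\big)\prod_{c\ne b}x_c^{-1/2}=(-v^2)^{k-1}(1-v^2)\Big(\frac{\prod x_b}{\prod y_j}\Big)^{1/2}.$$

Moving $x_k$ to the unit circle and symmetrizing gives (3.2), apart from the residues at $x_b=v^2x_c$. These are opposite for the two terms, because the last sum has no such pole. Their contours differ across the same annulus as before, so they cancel by the wheel conditions.

The formula for $Q^-$ follows by inverting the variables. ∎

### 3.2 The product formula

We use the nonabelian stable envelope [O, Theorem 2], which for quivers is constructed as in [AO2, §2.1]. For generic $z$, it extends an elliptic class from the stable locus to a unique class on $T^*N/G$ supported on $\mu^{-1}(0)$.

For generic $\theta$ the stable locus of $\mu^{-1}(0)$ is one free orbit. Let $x_\theta$ denote the weights of the tautological bundles on it. They are powers of $v$, and transposition gives $x_{-\theta}=x_\theta^{-1}$. On the stable locus, a class $\Psi$ supported on $\mu^{-1}(0)$ is a multiple $e_\theta(\Psi)$ of the fundamental class of the orbit.

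For the stability $\det$, denoted by $+$, the theorem gives a class $\Psi_0$ with the following properties:

- $e_+(\Psi_0)=1$;
- $x\to q^\lambda x$ multiplies $\Psi_0/\vartheta(N)$ by $z^\lambda$;
- $z\to q^tz$ multiplies $\Psi_0$ by $(x/x_+)^t$;
- its poles lie on divisors $z^{\beta'}v^k\in q^{\mathbb Z}$, with $\beta'$ a nonzero dimension vector.

It is constructed algebraically from $E$, so it is modular and has a $q$-expansion. Put
$$\Psi_\gamma=\pm\Psi_0\prod_\beta\vartheta(vz^{-\beta}),\qquad C=\Big((u-v)\frac{(qu^2)_\infty}{(q)_\infty}\Big)^n.$$

**Theorem 3.2.** *For a suitable choice of the sign,*
$$I^\eta(\Psi_\gamma)=C\prod_\beta(qvz^\beta)_\infty(qvz^{-\beta})_\infty\cdot\hat\tau(\eta;z).$$
*With a sign independent of $\theta$,*
$$e_\theta(\Psi_\gamma)=\pm\prod_{\theta\cdot\beta>0}\vartheta(vz^{-\beta})\prod_{\theta\cdot\beta<0}\big(-\vartheta(vz^\beta)\big).$$
*The shift $z\to q^tz$ multiplies $\Psi_\gamma/\prod_\beta\vartheta(z^\beta)$ by $x^t$.*

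The first formula is a counterpart of the factorization of vertex functions conjectured by H. Dinkins and A. Smirnov [DS].

**Proof.** For a character $t$ of $G$ put
$$J_t=C^{-1}v^{\dim G}(u-v)^n\,\chi(x^{t-t_0/2}\Psi_0\Phi).$$
We claim that, coefficientwise in $q$,
$$\lim_{k\to\infty}x_\theta^{-k\theta}J_{t+k\theta}=x_\theta^{t-t_0/2}\,e_\theta(\Psi_0).\tag{3.3}$$

Each $q$-coefficient of the argument of $\chi$ is a combination of classes of sheaves on $\mu^{-1}(0)$. After twisting by $x^{k\theta}$ with $k\gg0$, the invariants of such a sheaf are its fiber on the stable orbit. The elliptic fundamental class is the structure sheaf times $v^{-\dim G}(qv^2\mathfrak g)_\infty(qu^2\mathfrak g)_\infty$. On the orbit we have $v(N+N^\vee)=\mathfrak g+v^2\mathfrak g$, so this factor times $\Phi$ equals $v^{-\dim G}C/(u-v)^n$. This proves (3.3).

Formula (3.3) also holds for $\theta=t_0$, with $x_\theta=x_+$ and $e_\theta=1$. Indeed, suppose a module is strictly semistable at a point of the segment from $\det$ to $t_0$. Its stable factors have root dimension vectors $\gamma_0,\beta_1,\dots$, where $\gamma_0$ contains $\infty$. Since $(\gamma_0,\gamma_0)=2$, we get
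$$2\Big(\gamma,\sum\beta_j\Big)=\Big(\sum\beta_j,\sum\beta_j\Big)>0 .$$
So some $\beta_j$ is positive on the whole segment, a contradiction.

Put $z_t=q^tz$. By Proposition 3.1, $\eta\mapsto I^\eta(x^t\Psi_0)$ is a $z_t$-trace. By Lemma 1.2 it equals $Cc_t\,\hat\tau(\eta;z_t)$ for a scalar $c_t$. Evaluating on $Q^\mp$ gives
$$J_t=\pm c_t\,\hat\tau(Q^-;z_t),\qquad J_{t+t_0}=\pm c_t\,\hat\tau(Q^+;z_t).$$
By Proposition 1.5,
$$J_{t+t_0}=\pm z_t^{2\nu}v^n\prod_\beta\frac{1-uz_t^\beta}{1-vz_t^\beta}\cdot J_t .$$

The limit (3.3) along $t_0$ is nonzero. This forces $\nu=0$, the sign $+$, and $x_+^{t_0}=v^n$. Solving the recursion, we get
$$J_t=x_+^tv^{-n/2}\prod_\beta\frac{(vz_t^\beta)_\infty}{(uz_t^\beta)_\infty}.\tag{3.4}$$
At $t=0$ this determines $c_0$. The first formula follows, since $\vartheta(vz^{-\beta})=v^{1/2}z^{-\beta/2}(uz^\beta)_\infty(qvz^{-\beta})_\infty$.

Now substitute (3.4) into (3.3) for general $\theta$, and put $b=(t+k\theta)\cdot\beta$. As $b\to+\infty$, the factor of $\beta$ tends to $1$. As $b\to-\infty$, it is asymptotic to $v^{1-2b}\vartheta(vz^\beta)/\vartheta(uz^\beta)$. Hence
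$$x_\theta^t=x_+^t\prod_{\theta\cdot\beta<0}v^{-2t\cdot\beta},\qquad e_\theta(\Psi_0)=\prod_{\theta\cdot\beta<0}\frac{\vartheta(vz^\beta)}{\vartheta(uz^\beta)}.$$
This proves the second formula. Taking $\theta=-\det$ gives $x_+^t=\prod_\beta v^{t\cdot\beta}$, which proves the last claim. ∎

## Chapter 4: 3d mirror symmetry

### 4.1 Off-shell stable envelopes

We return to $d$. For $p\in X^{\mathsf A}$, with $\xi=\xi_p$, define
$$\Psi^p=\operatorname*{Sym}_{W/W_p}\left[\Psi_p\big(x\,\xi_p(a)^{-1};z_p\big)\prod_{w(\xi)\ne0}\vartheta\big(v^{-\operatorname{sgn}w(\xi)}x^w\big)\prod_{\alpha(\xi)>0}\frac{\vartheta(v^2x^\alpha)}{\vartheta(x^\alpha)}\right].$$
Shuffle formulas of this shape go back to [AO1, S, B]. By the definition of $z_p$,
$$(x,a)\to(q^\lambda x,q^ma)\quad\text{multiplies}\quad\Psi^p/\vartheta(N)\quad\text{by}\quad z^\lambda L_m^{-1}|_{p^!}.\tag{4.1}$$

**Proposition 4.1.** *The function $\Psi^p$ is an elliptic class supported on $\mu^{-1}(0)$. On $X$ it defines the class $\varsigma_p\vartheta(N^-_{p^!})\operatorname{Stab}^X(p)$ for some sign $\varsigma_p$.*

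**Proof.** Let $(T^*N)_{\le0}$ and $G_{\le0}$ be the parts of nonpositive $\xi$-weight. Pull $\Psi_p$ back to $(T^*N)_{\le0}$. Multiply it by the Euler class of $u^2\mathfrak g_{<0}$, localized by the section $\mu_{<0}$. Then push it forward along
$$G\times_{G_{\le0}}(T^*N)_{\le0}\to T^*N.$$
By localization the result is $\pm\Psi^p$. It is supported on $\mu^{-1}(0)\cap G\cdot(T^*N)_{\le0}$. On the stable locus it therefore comes from a class on $X$ supported on the attracting locus of $-\sigma$.

Let $r$ be a fixed point in this support. Choose an $\mathsf A$-homogeneous semi-invariant $f$ of weight $x^{-k\theta}$ with $f(r)\neq0$. Its $\xi_r$-weight is zero, so its $\xi_p$-weight is $k(\ell(r)-\ell(p))$. This is nonnegative, because $f$ does not vanish on $(T^*N)_{\le0}$. If it is zero, the $\xi_p$-limit of $r$ is stable, and $r=p$.

Near $p$ the map above is an embedding. So the restriction of the class to $p$ is $\pm e_\theta(\Psi_p)\vartheta(N_p^-)$. By Theorem 3.2 this is $\pm\vartheta(N^-_{p^!})\vartheta(N_p^-)$. By (4.1) the class is a section of the required bundle. Uniqueness of stable envelopes finishes the proof. ∎

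### 4.2 The $q$-expansion

Let $\mathcal F$ be the space of functions from $X^{\mathsf A}$ to $\mathbb C(v^{1/2},z^{1/2})$. Let $\mathcal K\subset\mathcal F$ be the $\mathbb C(v^{1/2})$-span of the fixed point restrictions of $K_{\mathsf T^!}(X^!)$.

**Theorem 4.2.** *The coefficient of every monomial in $q,x,a$ in the vector*
$$\boldsymbol\Psi=\big(L_\delta^{1/2}|_{p^!}\,\Psi^p\big)_{p\in X^{\mathsf A}}$$
*lies in $\mathcal K$.*

**Proof.** We compute $I^\eta(\Psi^p)$ term by term in the symmetrization. By (2.1), a weight $y=x^w$ with $w(\xi)>0$ contributes
$$v^{\lfloor w(\eta)\rfloor+1/2}\,(uy_+)_\infty/(vy_+)_\infty .$$
A weight with $w(\xi)<0$ contributes $v^{-\lfloor w(\eta)\rfloor-1/2}(uy_-)_\infty/(vy_-)_\infty$. A root $y=x^\alpha$ with $\alpha(\xi)>0$ contributes $v^{-2\lfloor\alpha(\eta)\rfloor-1}(v^2y_+)_\infty/(u^2y_+)_\infty$.

Each of these is a power of $v$ plus terms of positive $\xi$-weight. The remaining factors have $\xi$-weight zero and form the integrand of $I^\eta(\Psi_p)$. After taking the constant term in $x$, the $\xi$-weight of $a^\nu$ is $\nu(\sigma)$. So $I^\eta(\Psi^p)$ has no terms of negative $\sigma$-degree, and its part of degree zero is
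$$v^{\frac12\sum_w\operatorname{sgn}w(\xi)}\sum_{\pi\in W_p\backslash W}v^{\kappa_p(\pi\eta)}\,I^{\pi\eta}(\Psi_p).$$

Since $\xi_p(\delta)=\delta-\varepsilon$, we have $L_\delta|_{p^!}=z_p^{-\varepsilon}v^{-\sum\operatorname{sgn}w(\xi)}$. By Theorem 3.2 and (1.3), the part of degree zero of $I^\eta(\boldsymbol\Psi)$ is
$$C\cdot(q\,TX^!)_\infty\cdot[\mathcal T^\eta].$$
This is a series in $q$ with coefficients in $\mathcal K$.

Now project $\boldsymbol\Psi$ to $\mathcal V=\mathcal F/\mathcal K$. The operators $z^\lambda$ and $L_\sigma^{\pm1}$ preserve $\mathcal K$, so the image is quasiperiodic by (4.1). It satisfies the wheel conditions by Proposition 4.1. Its constant terms contain only positive $\sigma$-degrees. By Theorem 2.2 it is zero. ∎

### 4.3 Proof of Theorem 0.3

Put
$$\mathfrak m_{rp}=\varsigma_p\vartheta(N^-_{p^!})\operatorname{Stab}^X(p)|_r .$$
The columns of this matrix are elliptic classes on $X$, so far meromorphic in $z$. We must study the rows.

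**Gluing.** The variety $T^*N/\!/_\theta G$ is smooth, and its fixed components are compact. Different points $r$ lie on different components, since their tautological weights differ. Integrating over the component of $r$ expresses $\mathfrak m_{rp}$ through finitely many derivatives of $\Psi^p$ in $x$. The coefficients of this expression depend on neither $p$ nor $z$.

By Theorem 4.2, for generic $a$ the $q$-coefficients of each row lie in $L_\delta^{-1/2}\mathcal K$. Consider a divisor on which a primitive character in $z,v$, nontrivial in $z$, equals a root of unity. For small $q$ the row is regular along it and lies in $L_\delta^{-1/2}K_{\mathsf T^!}(X^!)^{an}$. These conditions are analytic identities in $q$, so they hold for all $q$.

The matrix $\mathfrak m$ does not depend on the presentation of $E$, and its poles lie on torsion divisors involving $z$. Each such divisor has the above form in some presentation. So $\mathfrak m$ is holomorphic. Over a divisor that involves only $v$ the fixed locus is finite, and there is no gluing condition. Thus $\mathfrak m$ is an elliptic class on $X\times X^!$.

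**Quasiperiods and triangularity.** By Theorem 3.2, the shift $z\to q^tz$ multiplies $\Psi^p/\prod_\beta\vartheta(z_p^\beta)$ by $x^t\xi_p(a)^{-t}$. The restriction of $x^t$ to $r$ does not depend on $p$. This is condition 2 of section 0.4.

By Proposition 4.1, $\mathfrak m_{rp}=0$ unless $p=r$ or $\ell(p)<\ell(r)$. Also $\mathfrak m_{rr}=\varsigma_r\vartheta(N_r^-)\vartheta(N^-_{r^!})$.

**Support.** Let $\mathfrak m'$ be the matrix obtained from the same functions $\Psi^p$ with the stability $-\theta$. Its rows are also elliptic classes on $X^!$, triangular in the opposite direction.

Transposition identifies the quotients for $\theta$ and $-\theta$ and inverts $x$ and $a$. So the columns of $\mathfrak m'(a^{-1})$ are classes on $X$ supported on the opposite attracting locus. As in the duality of stable envelopes [AO1],
$$\sum_r\frac{\mathfrak m_{rp}(a)\,\mathfrak m'_{rp'}(a^{-1})}{\vartheta(T_rX)}=(-1)^n\delta_{pp'}\,\vartheta(T_{p^!}X^!).\tag{4.2}$$

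Indeed, the sum is a pushforward with compact support, so it is holomorphic in $a$. Under $a\to q^ma$ it is multiplied by $L_m|_{p'^!}/L_m|_{p^!}$. So it vanishes unless $\ell(p)=\ell(p')$, and then only $r=p=p'$ contributes. In that term, the factors of nonzero $\xi$-weight multiply to $\vartheta(T_pX)$. What remains is $e_\theta(\Psi_p)e_{-\theta}(\Psi_p)$, which is given by Theorem 3.2.

Inverting (4.2), we see that the rows of $\mathfrak m$ and $\mathfrak m'$ are dual under the integration pairing on $X^!$, up to factors independent of $z$.

Let $Z_\pm$ be the attracting loci of $\pm\theta$, and let $K_{Z_\pm}$ be the K-groups with these supports. The attracting cells give bases of them that are triangular, with Euler classes on the diagonal. So $K_{Z_+}$ and $K_{Z_-}$ are dual lattices.

Localize at a general point of a divisor in a K-theoretic chart. The functions on its fixed locus in $\operatorname{Spec}\mathcal A_0$ have weights on one line. They have positive degree, so the weights lie on one ray. Hence the fixed locus in $X^!$ lies in $Z_+$ or in $Z_-$.

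In the first case the localized K-group is $K_{Z_+}$, and there is nothing to prove. In the second case it is $K_{Z_-}$. The rows of $\mathfrak m'$ then form a basis of it, because they have the determinant of the cell basis. By duality the rows of $\mathfrak m$ lie in $K_{Z_+}$.

So $\varsigma_r\mathfrak m_{r\bullet}/\vartheta(N_r^-)$ is the stable envelope of $r^!$. ∎

## Chapter 5: Explicit examples

### 5.1 Hilbert scheme

For one vertex with one loop and one framing edge, both $X$ and $X^!$ are $\operatorname{Hilb}(\mathbb C^2,n)$ [BFN3]. The weights of $\mathbb C^2$ are $ua^{\pm1}$ for $X$ and $vz^{\pm1}$ for $X^!$. Up to a character, $L_\delta=\mathcal O(1)$, which is the determinant of the usual polarization.

So Theorem 0.3 contains the self-duality of the usual elliptic stable envelopes. This is the input used in [K, KS] to derive the Gorsky–Neguț conjecture.

For $n=2$ put $\Xi=\vartheta(u^2)^2\vartheta(ua)^2\vartheta(uax_1/x_2)\vartheta(v^2x_1/x_2)/\vartheta(x_1/x_2)$. The two off-shell envelopes are
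$$\operatorname{Sym}\ \Xi\,\vartheta(ux_1)\,\vartheta\Big(\frac{vx_2}{z^2}\Big)\vartheta\Big(\frac{zax_2}{x_1}\Big),\qquad\operatorname{Sym}\ \Xi\,\vartheta\Big(\frac{ux_1}{z^2}\Big)\vartheta(vx_2)\,\vartheta\Big(\frac{ax_2}{zx_1}\Big).$$
They are equal at $z=1$ and opposite at $z=-1$. This is the gluing condition of parity $\mathcal O(1)$ along the compact curve of weight $z^2$.

### 5.2 Quivers with several loops

Take one vertex with $g\ge2$ loops, dimension at most $3$, and any nonzero framing. Then $X^{\mathsf A}$ is finite, as observed by I. Losev [FG]. M. Finkelberg and E. Goncharov expected these Coulomb branches to have symplectic resolutions. They found one for dimension $2$ and framing $1$, where the Coulomb branch is a Slodowy slice in the nilpotent cone of $\mathfrak{sp}(2g)$.

Theorem 0.2 gives the resolution in all these cases, and Theorem 0.3 shows that it is the 3d mirror of the quiver variety.
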